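# Maximal real entropy occurs only on rational surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be an automorphism with positive entropy of a non-rational complex projective surface. We prove that its measure of maximal entropy gives no mass to any totally real, real-analytic surface. Hence a real automorphism of positive entropy of a K3 or Enriques surface always has strictly smaller entropy on the real locus. This answers a question of Moncet. We also show that a real K3 surface has concordance $1$ if and only if its real automorphism group is finite.

## 1. Introduction

Let $X$ be a smooth, geometrically irreducible, real projective surface with $X(\mathbf R)\neq\emptyset$. Let $f$ be a real automorphism with positive entropy on $X(\mathbf C)$, and put
$$\varrho(f)=h_{\rm top}(f|X(\mathbf R))\,/\,h_{\rm top}(f|X(\mathbf C))\in[0,1].$$
Moncet [M1, Questions 1.6 and 1.7] asked whether $\varrho(f)=1$ can occur on a K3 or Enriques surface, and whether $\varrho(f)=0$ can occur at all. See also [Ca4]. The following was known.

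- On rational surfaces $\varrho(f)=1$ occurs (Bedford–Kim [BK], Diller–Kim [DK]).
- On abelian surfaces $\varrho(f)=1/2$, and on K3 surfaces $\varrho(f)$ can be arbitrarily small [M1].
- Cao [Cao] recently constructed a K3 example with $\varrho(f)=0$, which answers the second question.
- Cohen [Co] gave the first K3 example with $\varrho(f)>1/2$, and records the first question as open.

To my knowledge, no obstruction to $\varrho(f)=1$ was known on K3 or Enriques surfaces in general. We settle the first question in the negative. Write $\mu_f$ for the unique measure of maximal entropy of $f$ on $X(\mathbf C)$.

**Theorem A.** *Let $X$ be a smooth complex projective surface which is not rational, and let $f$ be an automorphism of $X$ with positive entropy. Then $\mu_f(S)=0$ for every totally real, real-analytic surface $S\subset X$.*

Here $S$ is a locally closed submanifold. It need not be compact or invariant.

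**Theorem B.** *Let $X$ be a real surface as above which is not rational over $\mathbf C$. Every real automorphism $f$ with positive entropy on $X(\mathbf C)$ satisfies*
$$h_{\rm top}(f|X(\mathbf R))<h_{\rm top}(f|X(\mathbf C)).$$
*Moreover, the proportion of real points among the isolated fixed points of $f^n$ tends to $0$.*

By [BK], the hypothesis on $X$ cannot be dropped from either theorem.

For a real ample divisor $D$, let $\operatorname{mvol}_{\mathbf R}(D)$ be the largest length of the real locus of a real effective divisor in the class of $D$. Moncet's *concordance* $\alpha(X)$ is the supremum of the exponents $\alpha$ for which $\operatorname{mvol}_{\mathbf R}(D)\ge c\operatorname{vol}_{\mathbf C}(D)^\alpha$ holds, with a fixed $c>0$, for all real ample classes divisible by some fixed integer.

**Corollary C.** *Every surface as in Theorem B that has a real automorphism of positive entropy satisfies $\alpha(X)<1$. A real projective K3 surface with real points satisfies $\alpha(X)=1$ if and only if $\operatorname{Aut}(X_{\mathbf R})$ is finite.*

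**Idea of the proof.** The essential case is that of a K3 surface. Preservation of volume forces the stable current $T^+$ to have mass near every point of a generic unstable leaf. Suppose that $\mu_f$ charges a totally real surface. Then $T^+$ meets generic unstable leaves only along real lines. Near a non-real disc in such a leaf, $T^+$ is therefore trapped between the neighbouring unstable leaves.

Using Green's formula, we transport the trapped mass along the leaf towards the real line, with almost no loss. This contradicts $f^*T^+=\lambda T^+$, provided that the tubes carrying the mass widen more slowly than the dynamics contracts them. The widening is governed by two exponents of harmonic measure, one stable and one unstable. After possibly replacing $f$ by $f^{-1}$, they satisfy the required inequality in the weak sense. The freedom to choose the limit point on the real line makes the inequality strict.

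**Notation.** $D(a,r)$ is an open disc, $D_r=D(0,r)$, and $dd^c\log|z|$ is the unit Dirac mass. The letters $c,C$ denote positive constants that may change from line to line.

## 2. Green currents on K3 surfaces

In §§2–6, $X$ is a projective K3 surface and $f$ has entropy $\log\lambda>0$. Passing to an iterate, we assume that $f^*\Omega=\Omega$, where $\Omega$ is a nonzero holomorphic $2$-form. We use the following standard facts.

**(F1)** There are closed positive $(1,1)$-currents $T^\pm$ with continuous local potentials such that $f^*T^\pm=\lambda^{\pm1}T^\pm$. The measure $\mu=T^+\wedge T^-$ is ergodic, gives no mass to curves, and is the unique measure of maximal entropy. This holds on every projective surface [Ca2, Ca3, DS].

**(F2)** There is a birational morphism $\pi:X\to X_0$ onto a normal projective surface that contracts exactly the curves orthogonal to both $[T^+]$ and $[T^-]$. Let $\mathcal C$ be their union. The currents $T^\pm$ descend to $X_0$ with continuous local potentials. On $X_0$ we have $T^++T^-=\omega_0+dd^cg$, with $\omega_0$ Kähler and $g$ continuous [CD, §2 and appendix].

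**(F3)** For almost every $x$, the unstable manifold $W^u(x)$ is the image of an injective holomorphic immersion $\varphi^u_x:\mathbf C\to X$ with $\varphi^u_x(0)=x$. It is unique up to a linear change of variable and can be chosen measurably in $x$. Thus
$$f^n\varphi^u_x(z)=\varphi^u_{f^nx}(a_n(x)z).$$
If $\|(\varphi_x^u)'(0)\|$ is taken constant, then $\log|a_1|$ is bounded and $\frac1n\log|a_n|\to\chi>0$ as $n\to\pm\infty$. The diameter of $f^{-n}\varphi_x^u(D_R)$ tends to $0$ as $n\to+\infty$. Two unstable manifolds are equal or disjoint. The stable parametrizations $\varphi_x^s$ have the symmetric properties [CD, §3].

**(F4)** Put $m^u_x=(\varphi^u_x)^*T^+$ and $m^s_x=(\varphi^s_x)^*T^-$. Up to normalization, these are the conditional measures of $\mu$ on unstable and stable manifolds [Ca2, Du, CD]. The argument goes back to [BLS].

Write $K_x^u$ and $K_x^s$ for their supports. By (F4) and the differentiation theorem for Radon measures, the following hold for almost every $x$, and likewise on stable manifolds:

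- $m_x^u(D_r)\ge r^3$ for small $r$, so $0\in K_x^u$;
- a given $\mu$-null set pulls back to an $m^u_x$-null set;
- if $x$ lies in a given Borel set $Y$, then $0$ is an $m^u_x$-density point of $(\varphi_x^u)^{-1}(Y)$.

Also $(\varphi^u_x)^*T^-=0$. Indeed, it equals $\lambda^{-n}(f^{-n}\varphi_x^u)^*T^-$, which has potentials of size $O(\lambda^{-n})$ on each disc.

The following use of entire curves is in the spirit of [DS] and [M2].

**Lemma 2.1.** *A holomorphic map $\xi:\mathbf C\to X_0$ is constant if $\xi^*T^-=0$ and $\xi^*T^+$ has finite mass.*

*Proof.* Since $g$ is bounded, Jensen's formula shows that $\xi^*\omega_0$ has finite mass. So $\xi$ extends to $\mathbf P^1$. Suppose it is not constant, and let $\Gamma\subset X$ be the strict transform of its image. The measure $\xi^*T^-$ has no atom at infinity, so $[T^-]\cdot\Gamma=0$.

The integral classes $[f^{-n}\Gamma]$, $n\ge0$, have constant self-intersection and bounded intersection with $[T^+]+[T^-]$. By the Hodge index theorem they form a finite set. So $[\Gamma]$ is periodic, and $[T^+]\cdot\Gamma=0$. Then $\pi$ contracts $\Gamma$, which is absurd. ∎

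**Lemma 2.2.** *There are $C_0>0$ and $\delta\in(0,1]$ such that each of the measures $m=m_x^u,m_x^s$ satisfies*
$$m(D(a,r))\le C_0(r/R)^\delta\, m(D(a,R))\qquad(a\in\mathbf C,\ 0<r\le R).\tag{2.1}$$

*Proof.* By symmetry we treat $m^u_x$. It suffices to find $l$ such that $m(D(a,r))\le\frac12m(D(a,lr))$ always holds.

Suppose there is none. After rescaling and composing with iterates of $f$, we get holomorphic maps $\xi_l:D_1\to X_0$ such that $\xi_l^*T^-=0$, the mass of $\xi_l^*T^+$ lies in $[1,\lambda]$, and $\xi_l^*T^+(D_{1/l})\ge1/2$. Pull-backs of $T^\pm$ are continuous under locally uniform convergence, because the potentials are continuous. The Brody–Zalcman lemma and Lemma 2.1 therefore show that $(\xi_l)$ is normal. For a limit $\xi$, the measure $\xi^*T^+$ has an atom at $0$. This contradicts continuity of its potential. ∎

**Lemma 2.3.** *For almost every $x$, we have $W^u(x)\subset\operatorname{supp}T^+$.*

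*Proof.* Suppose that $T^+=0$ on a small coordinate ball $U\subset X\setminus\mathcal C$. Then $(\pi f^n|_U)_{n\ge0}$ is normal. Otherwise, rescaling along discs in $U$ would give a nonconstant entire curve in $X_0$. Both currents would vanish on it, since $(f^n)^*T^+=0$ on $U$ and $(f^n)^*T^-$ has potentials of size $O(\lambda^{-n})$ there. This contradicts Lemma 2.1.

We claim that $T^-=0$ on $U$. Fix $p\in U$. By equicontinuity there is $r>0$ such that $f^nB(p,2r)\subset U$ whenever $n\geq0$ and $f^nB(p,r)$ meets $B(p,r)$. These maps are uniformly bounded and preserve $\Omega$. So there is $r'\in(0,r)$ such that, for all these $n$,
$$f^nB(p,2r)\supset B(f^nq,2r')\qquad (q\in B(p,r)).$$
By Poincaré recurrence for $\Omega\wedge\bar\Omega$, some $q\in B(p,r')$ returns to $B(p,r')$ infinitely often. At the return times, $f^{-n}B(p,r')\subset B(p,2r)$. Since $T^-=\lambda^{-n}(f^{-n})^*T^-$, the current $T^-$ has arbitrarily small potentials on $B(p,r')$. This proves the claim. By the first paragraph applied to $f^{-1}$, the family $(\pi f^{-n}|_U)_{n\ge0}$ is normal too.

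Now let $x\notin\mathcal C$ be generic, so that $f^{-n_i}x\to x$ for some $n_i\to\infty$. Suppose $y\in W^u(x)\setminus(\mathcal C\cup\operatorname{supp}T^+)$. Then $f^{-n_i}y\to x$, and normality shows that $Df^{-n_i}(y)$ is bounded. These linear maps preserve $\Omega$ and tend to zero on $T_yW^u(x)$, a contradiction. Finally, $W^u(x)\setminus\mathcal C$ is dense in $W^u(x)$. ∎

## 3. Potential theory off a subset of a line

Call a nonzero Radon measure $m$ on $\mathbf C$ *admissible* if it satisfies (2.1) and is carried by a straight line. In this section $m$ is admissible and $K=\operatorname{supp}m$. In §§3–4 the constants $c,C$ depend only on $C_0$ and $\delta$.

**Lemma 3.1.** *Let $a\in K$ and let $E$ be a Borel set such that $m(D(a,s)\setminus E)\le\frac14m(D(a,s))$ for all $s\le R$. Then $E\cap D(a,R)$ carries a probability measure $\nu$ with $\nu(D(z,r))\le C(r/R)^\delta$ for all $z$ and $r$.*

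*Proof.* Normalize so that $a=0$, $R=1$ and $m(D_1)=1$. The function $s\mapsto m(D_s)$ is continuous and positive. Choose $1=s_0>s_1>\cdots\to0$ with $m(D_{s_k})=2^{-k}$. For $k\ge1$ put
$$\ell_k=s_{k-1}-s_k,\qquad A_k=D_{s_k}\setminus D_{s_{k+1}}.$$
Then $m(E\cap A_k)\ge2^{-k-2}$. Let $\nu_k$ be the normalized restriction of $m$ to $E\cap A_k$. For $z\in A_k$ we have $D(z,\ell_k)\subset D_{s_{k-1}}$. Hence (2.1) gives $\nu_k(D(z,r))\le C(r/\ell_k)^\delta$ for all $z$ and $r$.

Put $\nu=\sum\ell_k\nu_k$. The annulus $A_k$ has width $\ell_{k+1}$. So among the indices $k$ for which a disc of radius $r$ meets $A_k$, all but the first two have lengths $\ell_k$ summing to at most $2r$. Each of the first two contributes at most $C\ell_k^{1-\delta}r^\delta\le Cr^\delta$. ∎

In particular $K\cap\overline D(a,R)$ has capacity at least $cR$. By Wiener's criterion, every point of $K$ is regular for the Dirichlet problem in the complement of $K$.

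**Lemma 3.2.** *Let $a\in K$. Let $v$ be subharmonic on $D(a,R)$, with $0\le v\le1$ and $v=0$ $m$-almost everywhere. Then $v\le1-c$ on $D(a,R/4)$, and $v(z)\le C(|z-a|/R)^c$.*

*Proof.* Lemma 3.1 and inner regularity give a probability measure with the same kind of bound on a compact set $E'\subset\{v=0\}\cap D(a,R/4)$. Its Green potential $G$ in $D(a,R)$ is continuous, at most $C$ everywhere, and at least $c$ on $D(a,R/4)$. The maximum principle off $E'$ gives $v+G/C\le1$. This proves the first bound. The second follows by iteration. ∎

For $a\in K$ and $r<R$, define
$$V_{K,a}(r,R)=\sup\{v(z):|z-a|\le r\},$$
where $v$ ranges over the subharmonic functions on $D(a,R)$ with $0\le v\le1$ and $v=0$ on $K$. This quantity increases with $r$ and decreases with $R$. It satisfies
$$V(r_1,r_3)\le V(r_1,r_2)V(r_2,r_3),\qquad r/R\le V(r,R)\le C(r/R)^c.\tag{3.1}$$
The lower bound is obtained by taking for $v$ the distance to the line, divided by $R$.

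The next lemma is related to Benedicks' estimates for such domains [Be].

**Lemma 3.3.** *Suppose $0\in K\subset\mathbf R$. Let $h\ge0$ be continuous on $\overline{D_1}$, invariant under conjugation, zero on $K$, superharmonic on $D_1\setminus K$ and harmonic on $D_{1/2}\setminus K$. Suppose that $h\ge1$ on $\{|z|=1,\ |\operatorname{Im}z|\ge1/2\}$. Then $h(ir)\ge cV_{K,0}(r,1)$ for $r\le1/8$.*

*Proof.* Every $v$ in the definition of $V$ satisfies $v\le2\operatorname{Re}(z^2)+3h$, by the maximum principle on $D_1\setminus K$. Since $2r^2\le V(r,1)/4$, we get $V(r,1)\le4\sup_{D_r}h$. Next,
$$\sup_{D_r}h\le Cr^{-2}\int_{D_{2r}}h\le Ch(ir).$$
The first inequality holds because $h$ is subharmonic on $D_{1/2}$. For the second, map the unit disc conformally onto the upper half of $D_{4r}$, sending $0$ to $ir$, and use the mean value property and symmetry. The derivative of this map is $O(r)$ on the preimage of $D_{2r}$. ∎

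**Lemma 3.4.** *Suppose $0\in K$ and $0<\rho<1$. For some $\tau>0$ there is a continuous function $v:\overline{D_1}\to[0,1]$ such that*
$$v=1\text{ on }\partial D_1,\qquad 0\le dd^cv\le\tau m,\qquad v\le2V_{K,0}(\rho,1)\text{ on }D_\rho .$$

*Proof.* Let $G$ be the Green operator of $D_1$, so that $dd^c(G\nu)=-\nu$. By (2.1), the operator $v\mapsto G(vm)$ is compact on $C(\overline{D_1})$. The equation $v+\tau G(vm)=0$ has only the zero solution, by the maximum principle on $\{v>0\}$ and $\{v<0\}$. Hence $v+\tau G(vm)=1$ has a unique solution $v_\tau$, and $dd^cv_\tau=\tau v_\tau m$.

The same maximum principle shows that $0\le v_\tau\le1$ and that $v_\tau$ decreases with $\tau$. The limit $v_\infty$ is subharmonic. It vanishes $m$-almost everywhere, because $G(v_\infty m)\le1/\tau$ for all $\tau$. By Lemma 3.2 it vanishes on $K\cap D_1$. So $\max_{\overline{D_\rho}}v_\tau$ decreases to $\max_{\overline{D_\rho}}v_\infty\le V(\rho,1)$. ∎

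## 4. A transfer inequality for closed currents

For an interval $I\subset\mathbf R$ with centre $c_I$, put
$$\Delta_I(s)=D(c_I+i|I|,s|I|)\cup D(c_I-i|I|,s|I|).$$
Let $T$ be a closed positive $(1,1)$-current with continuous local potentials on a domain in $\mathbf C^2$. Denote by $\|T\|^+_{I,r}$, $\|T\|^0_{I,r}$ and $\|T\|^-_{I,r}$ the values of
$$\int_{\Delta_I(s)\times D_r}T\wedge\left(\frac{dd^c|z|^2}{|I|^2}+\frac{dd^c|w|^2}{r^2}\right)$$
for $s=1/4$, $1/6$ and $1/8$ respectively. These quantities are invariant under rescaling of $z$ and $w$.

In this section $I=[-\frac12,\frac12)$, and $T$ is defined near $\overline{D_{10}}\times\overline{D_1}$.

Let $K\subset\mathbf R$ be either $\mathbf R$ or the support of an admissible measure, and put $U=D_{10}\setminus K$. Let $\mathcal F$ be a nonempty finite family of subintervals of $I$, each of length at most $1/2$. We fix smooth probability measures, invariant under conjugation, as follows:

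- $\sigma$ is supported in $\Delta_I(1/3)$ and has density at least $c$ on $\Delta_I(1/4)$;
- for $I'\in\mathcal F$, the measure $\sigma_{I'}$ is supported in $\Delta_{I'}(1/8)$ and has density at most $C|I'|^{-2}$.

Let $h$ and $P_{I'}$ be their Green potentials in $U$, extended by zero. Put
$$P=\sum_{I'\in\mathcal F}P_{I'},\qquad p=\inf_{\Delta_I(1/3)}P,\qquad \bar p=\max P.$$
By Harnack's inequality and the symmetry of the Green function,
$$p\asymp\int P\,d\sigma=\sum_{I'\in\mathcal F}\int h\,d\sigma_{I'}.\tag{4.1}$$

**Proposition 4.1.** *Let $0<\rho\le1/2$. Let $B\ge0$ be continuous on $\overline{D_{10}}\times\overline{D_1}$ and plurisubharmonic inside. Assume that:*

1. *$B\ge1$ for $|w|=1$;*
2. *$B\le p/(4\bar p)$ for $|w|\le\rho$;*
3. *$T\wedge dd^cB=0$ on $\{P>p/16\}\times D_1$.*

*Then*
$$\|T\|^+_{I,\rho}\le C\log(1/\rho)\max_{I'\in\mathcal F}\|T\|^-_{I',1}.$$

*Proof.* Put
$$q(w)=\frac{\log(1+|w|^2/\rho^2)}{\log(1+\rho^{-2})},\qquad u=P(z)-\bar pB+\frac p8\,(q(w)-2).$$
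The set $\{u\ge0\}$ is a compact subset of $\{P>p/16\}\times D_1$. On $\Delta_I(1/4)\times D_\rho$ we have $u\ge p/2$.

Let $\Phi$ be a smooth convex function with $\Phi=0$ on $(-\infty,0]$ and $\Phi'=1$ on $[p/4,\infty)$. Suppose first that $B$ is smooth. Since $T$ is closed and $\Phi(u)$ has compact support in $U\times D_1$,
$$-\int\Phi(u)\,T\wedge\sigma=\int h\,T\wedge dd^c\Phi(u)\ge\int h\,\Phi'(u)\,T\wedge dd^cu .$$
By (3), this gives
$$\int\Phi(u)\,T\wedge\sigma+\frac p8\int h\,\Phi'(u)\,T\wedge dd^cq\le\sum_{I'}\int_{U\times D_1} h\,T\wedge\sigma_{I'}.\tag{4.2}$$
In general, approximate $B$ from above near $\{u\ge0\}$ by smooth plurisubharmonic functions $B_n$. The convergence is uniform, and $T\wedge dd^cB_n\to0$ weakly near $\{u\geq0\}$. So (4.2) still holds.

We have $h\ge c$ on $\Delta_I(1/4)$, by comparison with the Green function of a half-disc. So the left side of (4.2) is at least $cp\,\|T\|^+_{I,\rho}/\log(1/\rho)$. By Harnack's inequality and (4.1), the right side is at most
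$$C\sum_{I'}\Big(\int h\,d\sigma_{I'}\Big)\|T\|^-_{I',1}\le Cp\max_{I'}\|T\|^-_{I',1}.\qquad∎$$

The next lemma shows that condition (2) becomes weaker when there are many target intervals.

**Lemma 4.2.** *Let $K\subset\mathbf R$ be the support of an admissible measure. Divide $I$ into $b\ge8$ equal intervals. Suppose that $\mathcal F$ consists of some of them, each containing a point $t\in K$ with $V_{K,t}(1/b,1)\ge V_*$. Then*
$$p/\bar p\ge c\,|\mathcal F|\,V_*/\log b.$$
*Moreover $P\le p/16$ within distance $\eta$ of $K$, where $\eta>0$ depends only on $b,C_0,\delta$.*

*Proof.* Apply Lemma 3.3, centred at $t$, to a constant multiple of $h$. With Harnack's inequality this gives $\int h\,d\sigma_{I'}\ge cV_{K,t}(1/b,1)$. By (4.1) and (3.1), we get $p\ge c|\mathcal F|V_*$ and $p\ge c/b$.

Let $\omega_{I'}$ be the harmonic measure in $U$ of $K\cap3I'$, where $3I'$ is the concentric interval of triple length. Lemma 3.2, applied to $1-\omega_{I'}$ on $D(t,1/b)$, and Harnack's inequality give $\omega_{I'}\ge c$ on $\Delta_{I'}(1/8)$. Comparison with the Green function of $D_{10}$ gives $P_{I'}\le C\log b$. By the maximum principle, $P_{I'}\le C(\log b)\,\omega_{I'}$ on $U$. The intervals $3I'$ have bounded overlap, so $\bar p\le C\log b$.

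Finally, $P$ is subharmonic on $\{|\operatorname{Im}z|<1/(2b)\}$ and vanishes on $K$. The last assertion follows from Lemma 3.2. ∎

We build the functions $B$ from families of graphs. A *family of plaques* is a family $(\gamma_y)_{y\in E}$ of holomorphic functions on $D_{20}$, continuous in $y$, with disjoint graphs, and with $\gamma_y(t)=y$ for some fixed $t\in I$. For a finite measure $\nu$ on $E$ put
$$u_\nu(z,w)=\int\log|w-\gamma_y(z)|\,d\nu(y).$$
Suppose that $|\gamma_y|\le2$ and that $\nu(D(a,r))\le Ar^\delta$ for all $a,r$. Harnack's inequality for $\log(5/|\gamma_y-\gamma_{y'}|)$ gives $|\gamma_y-\gamma_{y'}|\ge c|y-y'|^C$ on $\overline{D_{10}}$. Hence $\nu\{y:|w-\gamma_y(z)|<r\}\le CAr^c$ for $r\le1$. It follows that
$$\Big|u_\nu(z,w)-\int\log\max(|w-\gamma_y(z)|,r)\,d\nu(y)\Big|\le CAr^c\qquad(|z|\le10,\ r\le1).\tag{4.3}$$
So $u_\nu$ is continuous and plurisubharmonic. Since $T$ has continuous potentials, $T\wedge dd^cu_\nu$ is the $\nu$-average of the slices of $T$ on the graphs.

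**Lemma 4.3.** *There are $\rho_0\in(0,1/4)$ and $C_*$, depending only on $C_0,\delta$, with the following property. Let $I'$ be a half of $I$. Let $(\gamma_y)_{y\in E}$ be a family of plaques with $|\gamma_y|\le2\rho_0$, on whose graphs the slices of $T$ are carried by $\{z\in\mathbf R\}$. Suppose that $E$ satisfies the hypothesis of Lemma 3.1 for some admissible measure, with $a=0$ and $R=\rho_0$. Then*
$$\|T\|^+_{I,\rho_0}\le C_*\|T\|^-_{I',1}.$$

*Proof.* Take $K=\mathbf R$ and $\mathcal F=\{I'\}$, so that $p/\bar p\ge c$. Let $\nu$ be given by Lemma 3.1. By (4.3) in the variable $w/\rho_0$, we have $u_\nu-\log\rho_0\ge-C'$, with $C'>0$ independent of $\rho_0$. Put
$$B=\frac{u_\nu-\log\rho_0+C'}{\log(\rho_0^{-1}-2)}.$$
Then $B\ge0$, and conditions (1) and (3) of Proposition 4.1 hold. For $|w|\le\rho_0$ we have $B\le(\log3+C')/\log(\rho_0^{-1}-2)$. This gives (2) if $\rho_0$ is small. ∎

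## 5. Charts and plaques

From now until the end of §6, we assume for a contradiction that $\mu(S)>0$ for some totally real, real-analytic surface $S$. Near each of its points, $S$ is $\mathbf R^2$ in suitable holomorphic coordinates.

**Lemma 5.1.** *For almost every $x$, the measure $m^u_x$ is carried by a line through $0$. For almost every $x\in S$, the map $\varphi_x^u$ sends a neighbourhood of $0$ in this line into $S$. The same holds for stable manifolds.*

*Proof.* For almost every $x\in S$, the point $0$ is an $m_x^u$-density point of $(\varphi_x^u)^{-1}(S)$. In coordinates where $S=\mathbf R^2$, one component of $\varphi^u_x$ has nonzero derivative at $0$. Near $0$ it is real exactly on a smooth analytic arc $\Gamma$. The other component is real on a subset of $\Gamma$ accumulating at $0$, hence on $\Gamma$. So $(\varphi_x^u)^{-1}(S)=\Gamma$ near $0$.

Let $d(x)$ be the minimum, over lines $\ell$ through $0$, of the $m_x^u$-average of $\operatorname{dist}(\cdot,\ell)$ on $D_1$. The measure $m^u_{f^nx}|_{D_1}$ is a rescaled copy of $m^u_x|_{D_{1/|a_n|}}$. So $d(f^nx)\to0$ as $n\to+\infty$, for almost every $x\in S$. By the ergodic theorem, $d=0$ almost everywhere.

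Letting $n\to-\infty$, we see that all of $m^u_x$ is carried by a line. This line meets $\Gamma$ in a set accumulating at $0$, so they agree near $0$. ∎

Thus $m_x^u$ and $m_x^s$ are admissible. Put $V_x^u=V_{K_x^u,0}$ and $V_x^s=V_{K_x^s,0}$.

**Lemma 5.2.** *There are $\beta^u,\beta^s\in(0,1]$ such that, for almost every $x$ and every $R>0$,*
$$\lim_{r\to0}\frac{\log V_x^{u}(r,R)}{\log r}=\beta^u,\qquad\lim_{r\to0}\frac{\log V_x^{s}(r,R)}{\log r}=\beta^s.$$

*Proof.* Since $|a_n|\to\infty$, the set $Y=\{x:|a_n(x)|>1\text{ for all }n\ge1\}$ has positive measure. For $x\in Y$, let $n_k$ be the $k$-th return time to $Y$ and put $r_k=1/|a_{n_k}(x)|$. The sequence $r_k$ decreases, and $\frac1k\log r_k\to-\chi/\mu(Y)$.

By (3.1), $\log V^u_x(r_k,1)$ is a subadditive cocycle over the first return map. Kingman's theorem and monotonicity in $r$ give a constant limit for $x\in Y$ and $R=1$. By (3.1) it lies in $(0,1]$. For general $x$, past and future visits to $Y$ give the same limit for arbitrarily large and arbitrarily small $R$. Monotonicity in $R$ completes the proof. The stable case is symmetric. ∎

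Replacing $f$ by $f^{-1}$ if necessary, we assume that
$$\beta^u\le\beta^s=:\beta.\tag{5.1}$$

### Charts

Almost every $x$ lies in some $f^i(S)$. Choose measurably, from a countable family, a coordinate ball around $x$ in which such an iterate of $S$ is $\mathbf R^2$. By Lemma 5.1 we can normalize $\varphi^u_x$ to be real in these coordinates, with $K_x^u\subset\mathbf R$ and with derivative of constant norm at $0$. We then normalize $\varphi^s_x$ by
$$\Omega\big((\varphi^u_x)'(0),(\varphi_x^s)'(0)\big)=1.$$

Let $\tilde\varphi_x^s$ be a stable parametrization that is real in the chosen coordinates. The map
$$\Xi_x(z,w)=\varphi_x^u(z)+\tilde\varphi^s_x(w)-x$$
is a real local biholomorphism. Write $\Xi_x^*\Omega=Q_x(z)\,dz\wedge dw$ at the points of $\{w=0\}$, and put $\Theta_x(z,w)=\Xi_x(z,w/Q_x(z))$. Then:

- $\Theta_x(z,0)=\varphi^u_x(z)$ and $\Theta_x(0,w)=\varphi^s_x(w)$;
- $\Theta_x^*\Omega=dz\wedge dw$ at the points of $\{w=0\}$;
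- $z$ is real on $\Theta_x^{-1}(\mathbf R^2)$.

By Lusin's theorem there is a compact set $\Lambda_0$ of generic points, with $\mu(\Lambda_0)>3/4$, on which the coordinate ball is locally constant and on which $\varphi_x^u$, $\varphi_x^s$, $\tilde\varphi^s_x$ and $\operatorname{dist}(\cdot,K^u_x)$ vary continuously for locally uniform convergence. Rescale all unstable parameters by one constant, and the stable parameters by its inverse. We may then assume that the $\Theta_x$, $x\in\Lambda_0$, form a compact family of embeddings of a neighbourhood of $\overline{D_{100}}\times\overline{D_{r_0}}$, for some $r_0>0$.

**Lemma 5.3.** *Let $x,x'\in\Lambda_0$ and suppose $f^n\varphi^u_x=\varphi^u_{x'}\circ\ell$, where $\ell$ is affine with slope $a$. Put $A=C(e^{|n|}+|a|+|a|^{-1})^C$, with $C$ large. For $|z|<90$, $|\ell(z)|<90$ and $|w|<1/A$,*
$$\Theta_{x'}^{-1}f^n\Theta_x(z,w)=\big(\ell(z)+O(A|w|),\ w/a+O(A|w|^2)\big).$$

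*Proof.* The map $f^n$ is $e^{C|n|}$-Lipschitz. So the left side is a well-defined, uniformly bounded holomorphic map for $|w|<ce^{-C|n|}$. On $\{w=0\}$ it equals $(\ell(z),0)$ and has Jacobian $1$. Apply Cauchy's estimates. ∎

### Plaques

Let $x\in\Lambda_0$, and let $y\in\mathbf C$ be small with $x'=\varphi^s_x(y)\in\Lambda_0$. The map $\Theta_x^{-1}\varphi^u_{x'}$ is close to $z\mapsto(z,0)$ on $D_{90}$. So its image contains a graph $w=\gamma_{x,y}(z)$ over $D_{80}$, with $\gamma_{x,y}(0)=y$. For fixed $x$, these graphs are disjoint by (F3), and $\gamma_{x,0}=0$.

The map $\varphi^u_{x'}$ is real, $K^u_{x'}\subset\mathbf R$, and $K^u_{x'}$ varies continuously on $\Lambda_0$. This gives the following property.

**(P)** *The slice of $T^+$ on the graph of $\gamma_{x,y}$ is carried by points at which $z$ is real and $\operatorname{dist}(z,K_x^u)=o(1)$. The estimate is uniform in $x$ as $y\to0$.*

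Choose a compact set $\Lambda_1\subset\Lambda_0$ of positive measure on which two limits are uniform: $\frac1n\log|a_{-n}|\to-\chi$, and the convergence of the frequency of backward visits to $\Lambda_0$. Put $E_x=(\varphi^s_x)^{-1}(\Lambda_1)$.

**Lemma 5.4.** *As $y\to0$ in $E_x$, we have $\gamma_{x,y}(z)=y(1+o(1))$, uniformly for $x\in\Lambda_1$ and $|z|\le50$.*

*Proof.* Put $x'=\varphi^s_x(y)$ and $l=\lfloor c_1\log(1/|y|)\rfloor$, with $c_1>0$ small. Since $\mu(\Lambda_0)>3/4$, there is $n\in[l,2l]$ such that both $f^{-n}x$ and $f^{-n}x'$ lie in $\Lambda_0$. The number $a=a_{-n}(x)$ satisfies $e^{-Cn}\le|a|\le e^{-\chi n/2}$. Since $f$ preserves $\Omega$, we have $f^{-n}x'=\varphi^s_{f^{-n}x}(y/a)$.

The function $\tilde\gamma=\gamma_{f^{-n}x,\,y/a}$ has no zero and has modulus less than $1$. The gradient estimate for the positive harmonic function $-\log|\tilde\gamma|$ gives, for $|z|\le70$,
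$$\tilde\gamma(az)=\frac ya\Big(1+O\big(|a|\log(1/|y|)\big)\Big)=\frac ya\,(1+o(1)).$$
Apply $f^n$ and Lemma 5.3. If $c_1$ is small, then $e^{Cn}|y|\to0$, and the image of this piece of graph is parametrized by $(z+o(1),\,y(1+o(1)))$. It is a piece of $W^u(x')$ through $x'$. By analytic continuation it contains the graph of $\gamma_{x,y}$ over $\overline{D_{50}}$. ∎

By Egorov's theorem, there is a compact set $\Lambda\subset\Lambda_1$ of positive measure on which the following hold uniformly.

- **(U1)** $m_x^s(D_r\setminus E_x)/m_x^s(D_r)\to0$ as $r\to0$.
- **(U2)** The limits in Lemma 5.2 hold for $R=1$.
- **(U3)** $m_x^u(D_r)\ge cr^3$ for $r\le1$.
- **(U4)** For each rational $\rho\in(0,1)$, Lemma 3.4 holds for $m_x^s$ with a constant $\tau(\rho)$ independent of $x$.

By compactness, $m_x^u(D_R)$ and $m_x^s(D_R)$ are bounded on $\Lambda$ for each $R$.

## 6. Proof of Theorem A for K3 surfaces

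### 6.1. Constants and good scales

Fix a rational number $\theta\in(0,\delta/4]$, and an integer $C_1$ with $2^{C_1-1}\ge\max(C_*,1/\rho_0)$. Fix $\varepsilon,\kappa>0$ such that $1/\varepsilon$ and $\theta/\varepsilon$ are integers and
$$7\varepsilon\le\theta^2/4,\qquad3(C_1+1)\kappa\le\theta^2/4.\tag{6.1}$$
We will choose a large power of two $b$, then a set $Z$, and finally a large integer $L$.

Fix a generic point $x_0$. Put $\varphi=\varphi^u_{x_0}$, $m=m^u_{x_0}$, $K=K^u_{x_0}$ and $I_0=[-\frac12,\frac12)$. For $m$-almost every $t$, the point $\varphi(t)$ is generic. Let $\psi_t$ be its stable parametrization, normalized by $\Omega(\varphi'(t),\psi_t'(0))=1$.

A *visit* of $t$ is an integer $n$ such that $x=f^n\varphi(t)\in\Lambda$. Its *multiplier* is the real number $a$ defined by
$$f^n\varphi(z)=\varphi^u_x(a(z-t)),\qquad f^n\psi_t(w)=\varphi^s_x(w/a).\tag{6.2}$$
Call $s\in\varepsilon\mathbf Z$ *good* for $t$ if some visit has $b^{s-\varepsilon}<|a|\le b^s$. Otherwise call it *bad*.

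**Lemma 6.1.** *If $b$ is large, then for $m$-almost every $t$ and all large $N$, at most $\kappa N$ elements of $\varepsilon\mathbf Z\cap[-N,N]$ are bad for $t$.*

*Proof.* List the visits as $(n_i)_{i\in\mathbf Z}$, and put $l_i=n_{i+1}-n_i$. Let $s_i$ be the logarithm of the modulus of the $i$-th multiplier. Then $|s_{i+1}-s_i|\le Cl_i$, and $s_i/i\to\chi/\mu(\Lambda)$ as $i\to\pm\infty$.

Each bad $s\in[-N,N]$ gives an interval of length $\varepsilon\log b$ that is jumped over by a step $s_i\to s_{i+1}$ with $|i|\le CN\log b$. These intervals are disjoint. So their number is at most
$$\frac C{\varepsilon\log b}\sum_{|i|\le CN\log b}l_i\,\mathbf 1_{\{l_i\ge\varepsilon\log b/C\}}.$$
The return time to $\Lambda$ is integrable. By the ergodic theorem, this quantity divided by $N$ has a constant limit as $N\to\infty$, and the limit tends to $0$ as $b\to\infty$. ∎

For $k\ge0$, let $n(t,k)$ be a visit whose multiplier $a(t,k)$ has the largest possible modulus not exceeding $b^k$. Since $s_i/i$ converges, $\log(b^k/|a(t,k)|)=o(k)$.

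By Egorov's theorem there are a set $Z\subset I_0\cap K$ with $m(Z)>0$, an integer $N_0$, and a sequence $A_k\geq1$ with $\log A_k=o(k)$, such that for every $t\in Z$:

- the bound of Lemma 6.1 holds for all $N\ge N_0$;
- $b^k/A_k\le|a(t,k)|\le b^k$ for all $k\ge0$.

### 6.2. Mass in thin tubes

For $t\in Z$, put $n=n(t,k)$, $a=a(t,k)$ and $x=f^n\varphi(t)$, and define
$$\Theta_{t,k}(z,w)=f^{-n}\Theta_x\big(a(z-t),\,w/a\big).$$
This chart is defined on $D(t,100b^{-k})\times D_{r_0b^k/A_k}$, and $\Theta_{t,k}(z,0)=\varphi(z)$.

Subdivide $I_0$ repeatedly into $b$ equal half-open intervals, and keep only those that meet $Z$. Intervals of generation $k$ have length $b^{-k}$. The *children* of an interval are its retained subintervals of the next generation. For each interval $I$ of generation $k$, choose $t_I\in Z\cap I$ and define
$$M(I,j)=\|\Theta_{t_I,k}^*T^+\|^0_{I,b^j}$$
whenever $2b^j\le r_0b^k/A_k$. By Lemma 2.3, $M(I,j)>0$.

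We have $\lambda^nm(D(t,r))=m^u_x(D_{|a|r})$. So (U3) and (2.1) give
$$c\,\lambda^{-n(t,k)}A_k^{-3}\le m(D(t,b^{-k}))\le Cb^{-\delta k}.\tag{6.3}$$
The current $\Theta_{t,k}^*T^+$ has a potential bounded by $C\lambda^{-n(t,k)}$. Integration by parts against a cutoff function, in the rescaled coordinates, gives
$$M(I,j)\le CA_k^3\,b^{-\delta k}.\tag{6.4}$$

Call a pair $(k,j)$, with $k\geq 0$ and $j\in\varepsilon\mathbf Z$, *thin* if
$$j\le(1-\theta^2/2)k-L/2.$$
For any fixed sequence $A_k'=e^{o(k)}$, we have
$$A_k'\,b^{\,j+C_1-k}\to0\quad\text{as }L\to\infty,\text{ uniformly over thin pairs.}\tag{6.5}$$

We now compare charts. Let $t,t'\in Z$ lie in the same interval of generation $k$, and let $k'\in\{k,k+1\}$. Then
$$m(D(t,b^{-k}))\le m(D(t',2b^{-k}))\le C(b)\,\lambda^{-n(t',k')}.$$
Together with (6.3) and the symmetric estimates, this gives $|n(t,k)-n(t',k')|=o(k)$, uniformly in $t,t'$. Apply Lemma 5.3 in the coordinates $(b^kz,b^{-k}w)$. Over $D(t',50b^{-k'})$, the transition maps between $\Theta_{t,k}$ and $\Theta_{t',k'}$ take the form
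$$(z,w)\mapsto\big(z+O(A_k'|w|),\ w+O(A_k'|w|^2)\big),\qquad A'_k=e^{o(k)}.$$

By (6.5) and Cauchy's estimates, these maps are $C^1$-close to the identity on the rescaled tubes when $L$ is large. We obtain the following comparison. Let $(k,j)$ be thin, let $I$ have generation $k$, and let $I'$ be a child of $I$. Let $t\in Z\cap I$ and $T=\Theta_{t,k}^*T^+$. If $j'\le j+C_1$ and $2b^j\le r\le b^{j'}/2$, then
$$M(I,j)\le C\Big(\frac r{b^j}\Big)^2\|T\|^+_{I,r},\qquad\|T\|^-_{I',r}\le C\Big(\frac{b^{j'}}r\Big)^2M(I',j'),\tag{6.6}$$
with an absolute constant $C$.

In the chart $\Theta_{t,k}$, the graphs of §5 become plaques $\gamma_y$ over $D(t,50b^{-k})$. They are indexed by the set $E=aE_x\cap D_{b^{j+C_1}}$ and satisfy $\gamma_y(t)=y$. Put $m_t=\psi_t^*T^-$. By (6.5), (P), (U1) and Lemma 5.4, the following hold uniformly as $L\to\infty$.

- **(Q1)** $\gamma_y=y(1+o(1))$.
- **(Q2)** $m_t(D_r\setminus E)=o(1)\,m_t(D_r)$ for all $r\le b^{j+C_1}$.
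- **(Q3)** The slices of $T$ on the plaques lie over real points within distance $o(1)\,b^{-k}$ of $K$.

### 6.3. One step

Put $e_1=1+7\varepsilon$ and $e_2=e_1-\theta$. Let $I$ have generation $k$. Call a child $I'$ of $I$ *$j$-usable* if it contains a point of $Z$ for which the three numbers
$$k,\qquad j+e_1-\varepsilon,\qquad j+e_2-\varepsilon$$
are good.

**Proposition 6.2.** *If $b$ is large and then $L$ is large, the following hold for every thin pair $(k,j)$ and every interval $I$ of generation $k$.*

(a) *Every child satisfies $M(I',j+C_1)\ge b^{-3C_1}M(I,j)$.*

(b) *Every $j$-usable child satisfies $M(I',j+e_1)\ge b^{-5\varepsilon}M(I,j)$.*

(c) *Fewer than $b^\theta$ of the $j$-usable children fail to satisfy $M(I',j+e_2)\ge b^{-5\varepsilon}M(I,j)$.*

*Proof.* For (a), work in the chart $\Theta_{t,k}$ with $t\in Z\cap I'$. Pass from $I$ to $I'$ by $\log_2b$ halvings, starting with a tube of radius $2b^j$. By (Q1)–(Q3), Lemma 4.3 applies at each halving after rescaling. In total the radius is multiplied by at most $b^{C_1-1}$, and the mass is divided by at most $b^{C_1-1}$. Now apply (6.6).

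Statements (b) and (c) both follow from this claim.

*Let $\mathcal F$ be a nonempty family of $j$-usable children. Suppose that either $e=e_1$, or $e=e_2$ and $|\mathcal F|\ge b^\theta$. Then some $I'\in\mathcal F$ satisfies $M(I',j+e)\ge b^{-5\varepsilon}M(I,j)$.*

We prove the claim by applying Proposition 4.1 to $K$ and $\mathcal F$, with $I$ rescaled to $[-\frac12,\frac12)$.

*The unstable estimate.* Each member of $\mathcal F$ contains a point $t'\in Z$ for which $k$ is good. By (6.2), monotonicity of $V$, (U2) and (5.1),
$$V_{K,t'}(b^{-k-1},b^{-k})\ge\inf_{x\in\Lambda}V^u_x(b^{-1-\varepsilon},1)\ge b^{-\beta(1+2\varepsilon)}$$
for large $b$. Since $\beta\le1$, Lemma 4.2 gives in both cases
$$p/\bar p\ge c\,b^{-\beta(e-5\varepsilon)}/\log b.\tag{6.7}$$

*The stable estimate.* Choose $t\in Z\cap I$ for which $j+e-\varepsilon$ is good, and work in the chart $\Theta_{t,k}$. There is a visit of $t$, at a point $x'\in\Lambda$, whose multiplier $a'$ satisfies
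$$b^{j+e-2\varepsilon}<R:=|a'|\le b^{j+e-\varepsilon}.$$
Use $w/a'$ as the vertical coordinate. By (6.2), $m_t$ becomes a multiple of $m^s_{x'}$.

Fix a rational number $\rho\in[2b^{-e+2\varepsilon},4b^{-e+2\varepsilon}]$, depending only on $b$ and $e$. Let $v$ be the function given by (U4) for $x'$ and $\rho$. By (U2), for large $b$,
$$v\le b^{-\beta(e-3\varepsilon)}\quad\text{on }D_\rho.\tag{6.8}$$

*The barrier.* Put $\nu=dd^cv$ on $D_1$, so that $\nu\le\tau(\rho)\,m^s_{x'}$. Write
$$v(w)=H(w)+\int\log|w-y|\,d\nu(y),$$
where $H$ is harmonic in $D_1$ and continuous on its closure. In the rescaled coordinates, define
$$B(z,w)=H(w)+\int_{E\cap D_1}\log|w-\gamma_y(z)|\,d\nu(y)+b^{-2}.$$
By (2.1), $\nu$ gives mass at most $C\tau(\rho)r^\delta$ to each disc of radius $r$. So (4.3), applied both to the plaques and to the constant graphs, lets us truncate the logarithms in $B$ and $v$ with an arbitrarily small error, uniformly in $L$. For a fixed truncation, the two integrals differ by $o(1)$, by (Q1) and (Q2). Hence, for large $L$,
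$$v(w)\le B(z,w)\le v(w)+2b^{-2}.$$
In particular $B\ge0$, and $B\geq1$ for $|w|=1$. By (6.7) and (6.8), for large $b$,
$$B\le3b^{-\beta(e-3\varepsilon)}\le p/(4\bar p)\qquad(|w|\le\rho).$$
By (Q3) and the last assertion of Lemma 4.2, $T\wedge dd^cB=0$ on $\{P>p/16\}\times D_1$ for large $L$.

*Conclusion.* Proposition 4.1 gives $I'\in\mathcal F$ such that, in the original coordinates,
$$\|T\|^+_{I,\rho R}\le C(\log b)\,\|T\|^-_{I',R}.$$
By (6.6),
$$M(I,j)\le C(\log b)\,\rho^2b^{2e}\,M(I',j+e)\le b^{5\varepsilon}M(I',j+e)$$
for large $b$. None of the lower bounds imposed on $b$ depends on $Z$ or $L$. ∎

### 6.4. Iteration

We assign a level $J(I)$ to intervals inductively, starting from $J(I_0)=-L$. Let $I$ have generation $k$ and level $j$. If $(k,j)$ is not thin, we stop at $I$. Otherwise each child $I'$ receives a type and a level.

| Type | Condition | Level $J(I')$ |
|---|---|---|
| 0 | not $j$-usable | $j+C_1$ |
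| 1 | $j$-usable, and the inequality in (c) fails | $j+e_1$ |
| 2 | $j$-usable, and the inequality in (c) holds | $j+e_2$ |

For $t\in Z$, let $I_k$ be the interval of generation $k$ containing $t$. As long as $J_k=J(I_k)$ is defined, let $q_i(k)$ be the number of steps of type $i$ among the first $k$.

*Type 0 is rare.* The levels $J_l$, for $l<k$, are distinct and lie in $[-L,k-1]$. If the step from $I_l$ has type 0, then one of $l$, $J_l+e_1-\varepsilon$ and $J_l+e_2-\varepsilon$ is bad for $t$. So for $L\ge N_0$,
$$q_0(k)\le3\kappa(L+k).\tag{6.9}$$

*Along some branch, a fixed proportion of steps are not of type 1.* Each interval has fewer than $b^\theta$ children of type 1, and at most $b$ children in all. So at most $2^kb^{2\theta k}$ intervals of generation $k$ are reached with $q_0+q_2\le\theta k$. By (2.1), their total $m$-measure is at most $C(2b^{-\delta/2})^k$.

We take $b$ so large that $2b^{-\delta/2}<1$. Choose $k_0$, independently of $L$, so that the sum of these bounds over $k\ge k_0$ is less than $m(Z)$. Then some $t\in Z$ satisfies
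$$q_0(k)+q_2(k)\ge\theta(k-k_0)\tag{6.10}$$
whenever $J_k$ is defined.

*This branch never stops.* By (6.1), (6.9) and (6.10), for large $L$,
$$J_k\le-L+(1+7\varepsilon)k-\theta^2(k-k_0)+(C_1+1)\,q_0(k)\le(1-\theta^2/2)k-L/2.$$
So $(k,J_k)$ is thin whenever it is defined. Hence it is defined for every $k$.

*The contradiction.* Proposition 6.2, (6.9) and (6.1) give
$$M(I_k,J_k)\ge M(I_0,-L)\,b^{-5\varepsilon k-9C_1\kappa(L+k)}\ge c(L)\,b^{-\theta^2k},$$
where $c(L)>0$ by Lemma 2.3. On the other hand, (6.4) gives $M(I_k,J_k)\le b^{-\delta k+o(k)}$. Since $\theta^2<\delta$, these bounds are incompatible as $k\to\infty$. This proves Theorem A for K3 surfaces. ∎

## 7. The remaining proofs

**Proof of Theorem A.** By [Ca1], $f$ descends to the minimal model of $X$, which is an abelian, K3 or Enriques surface. The blow-down preserves entropy and is an isomorphism outside a $\mu_f$-null curve. So we may assume that $X$ is minimal.

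On an abelian surface $\mu_f$ is the Haar measure, and the result is clear. The K3 case was proved above. On an Enriques surface, $f$ lifts to an automorphism $\tilde f$ of the K3 double cover. The image of $\mu_{\tilde f}$ has maximal entropy, so it is $\mu_f$. The preimage of $S$ is totally real and real-analytic, so the K3 case applies. ∎

**Proof of Theorem B.** The $C^\infty$ diffeomorphism $f|X(\mathbf R)$ has a measure of maximal entropy [N]. If the real and complex entropies were equal, this measure would be $\mu_f$, by uniqueness. But $\mu_f(X(\mathbf R))=0$ by Theorem A.

The isolated fixed points of $f^n$ equidistribute towards $\mu_f$ (see [Ca3] and [CD, §1.1]). Since $X(\mathbf R)$ is closed and has measure zero, the second assertion follows. ∎

**Proof of Corollary C.** The first statement follows from Theorem B and Moncet's inequality $\alpha(X)\le\varrho(f)$ [M1, Theorem 1.9]. Now let $X$ be a real K3 surface.

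Suppose that $\operatorname{Aut}(X_{\mathbf R})$ is finite. This group has a rational polyhedral fundamental domain in the convex hull of the integral nef classes of $X_{\mathbf R}$ [BLvL]. So the real nef cone is rational polyhedral. By Riemann–Roch, every nonzero integral nef class moves in a pencil. Then $\alpha(X)=1$ by [M1, Propositions 2.2 and 2.7].

Suppose that the group is infinite. It embeds in $\mathrm{GL}_{22}(\mathbf Z)$, so it has an element $g$ of infinite order. If $g$ has positive entropy, then $\alpha(X)<1$ by the first statement.

Otherwise $g$ preserves a unique genus one fibration, which is therefore real, and $\operatorname{vol}_{\mathbf C}(g^n_*D)\asymp n^2$ for every ample $D$. An iterate of $g$ acts by translations on the smooth fibres [Ca3]. We show that
$$\operatorname{mvol}_{\mathbf R}(g^n_*D)=O(n),\tag{7.1}$$
which gives $\alpha(X)\le1/2$.

Outside finitely many fibres, $X(\mathbf R)$ is a finite union of semialgebraic cylinders fibred in circles. After passing to an iterate, $g$ acts on each cylinder by
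$$(s,\vartheta)\mapsto(s,\ \vartheta+r(s)\bmod1),\qquad r(s)\in[0,1).$$
Here $\vartheta\in[0,1)$ is the normalized integral of the invariant differential of the fibre, measured from a semialgebraic section. Parameter integrals of semialgebraic functions are definable in the o-minimal structure $\mathbf R_{\rm an,exp}$ [CLR]. Hence so are $\vartheta$ and $r$.

Fix a real projective embedding of $X$. Let $D'\in|D|$ be real, and let $H$ be a real hyperplane meeting $g^nD'$ in a finite set. In each cylinder, split the real points of $D'\cap g^{-n}H$ according to the integer
$$i=\lfloor\vartheta+nr(s)\rfloor\in\{0,\dots,n\}.$$
The resulting finite sets belong to a single definable family with real parameters $(D',H,n,i)$. By uniform finiteness, their cardinalities are bounded. So $g^nD'(\mathbf R)$ meets $H$ in $O(n)$ points of the cylinders, uniformly in $D'$ and $H$. The excluded fibres contribute bounded length. The Cauchy–Crofton formula now gives (7.1). ∎

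The proof gives no uniform gap. Whether $\varrho(f)$ can be arbitrarily close to $1$ on K3 surfaces is not decided here.

## References

[Be] M. Benedicks, *Positive harmonic functions vanishing on the boundary of certain domains in $\mathbf R^n$*, Ark. Mat. 18 (1980).

[BK] E. Bedford, K. Kim, *Dynamics of rational surface automorphisms: linear fractional recurrences*, J. Geom. Anal. 19 (2009).

[BLS] E. Bedford, M. Lyubich, J. Smillie, *Polynomial diffeomorphisms of $\mathbf C^2$. IV: The measure of maximal entropy and laminar currents*, Invent. Math. 112 (1993).

[BLvL] M. Bright, A. Logan, R. van Luijk, *Finiteness results for K3 surfaces over arbitrary fields*, Eur. J. Math. 6 (2020); arXiv:1810.04905.

[Ca1] S. Cantat, *Dynamique des automorphismes des surfaces projectives complexes*, C. R. Acad. Sci. Paris 328 (1999).

[Ca2] S. Cantat, *Dynamique des automorphismes des surfaces K3*, Acta Math. 187 (2001).

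[Ca3] S. Cantat, *Dynamics of automorphisms of compact complex surfaces*, in Frontiers in Complex Dynamics, Princeton Univ. Press, 2014.

[Ca4] S. Cantat, *Automorphisms and dynamics: a list of open problems*, Proc. ICM 2018.

[Cao] J. Cao, *Dynamics on projective K3 surfaces: Herman rings*, arXiv:2609.38013.

[CD] S. Cantat, C. Dupont, *Automorphisms of surfaces: Kummer rigidity and measure of maximal entropy*, J. Eur. Math. Soc. 22 (2020); arXiv:1410.1202.

[CLR] G. Comte, J.-M. Lion, J.-P. Rolin, *Nature log-analytique du volume des sous-analytiques*, Illinois J. Math. 44 (2000).

[Co] E. Cohen, *A real K3 automorphism with most of its entropy in the real part*, arXiv:2506.03479.

[DK] J. Diller, K. Kim, *Entropy of real rational surface automorphisms*, Exp. Math. 30 (2021).

[DS] T.-C. Dinh, N. Sibony, *Green currents for holomorphic automorphisms of compact Kähler manifolds*, J. Amer. Math. Soc. 18 (2005).

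[Du] R. Dujardin, *Laminar currents and birational dynamics*, Duke Math. J. 131 (2006).

[M1] A. Moncet, *Real versus complex volumes on real algebraic surfaces*, Int. Math. Res. Not. (2012); arXiv:1106.2074.

[M2] A. Moncet, *Sur la dynamique des difféomorphismes birationnels des surfaces algébriques réelles : ensemble de Fatou et lieu réel* (2013).

[N] S. Newhouse, *Continuity properties of entropy*, Ann. of Math. 129 (1989).

Section and statement numbers in [CD] and [M1] refer to the arXiv versions.
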